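\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\m}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\arccosh}{\operatorname{arccosh}}

\title[Minimal surfaces of every large genus]{Minimal surfaces of every large genus in three-manifolds of positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed three-manifold of positive Ricci curvature contains embedded minimal surfaces of every sufficiently large genus, all of area less than twice the width. The metric is not assumed to be generic. The surfaces are doublings of a surface realizing the width, which may be degenerate and non-isolated. We also double, in an arbitrary metric, every isolated unstable two-sided minimal surface whose local homology is nontrivial.
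\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected oriented Riemannian three-manifold. We look for embedded surfaces $S\subset M$ with vanishing mean curvature,
\begin{equation}\label{1.1}
H_S=0,
\end{equation}
that is, for critical points of the area $|S|$. All surfaces are closed, connected and orientable. The second variation of area at a solution $\Sigma$ with unit normal $\nu$ is $-\int\phi J\phi$, where
\[
J=\Delta+q,\qquad q=|A|^2+\operatorname{Ric}(\nu,\nu).
\]
We call $\Sigma$ unstable if $J$ has a positive eigenvalue, and degenerate if $J$ has a kernel.

In the round sphere, Lawson \cite{L} found solutions of every genus. For a general metric with $\operatorname{Ric}>0$, Marques and Neves \cite{MN} proved that \eqref{1.1} has infinitely many embedded, possibly non-orientable, solutions, and Song \cite{So} removed the curvature assumption. These two theorems neither prescribe the genus nor bound the area. When $M$ is the three-sphere and $\operatorname{Ric}>0$, Chu \cite{C} obtained solutions of every genus with bounded area by min-max theory; see also Chu--Li--Wang \cite{CLW}.

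A second source of examples is doubling, in which two copies of a solution $\Sigma$ are joined by many small catenoidal necks. It was introduced by Kapouleas and Yang \cite{KY} and put in a general form by Kapouleas and McGrath \cite{KM}. Chu and Stern \cite{CS} proved that in a \emph{generic} metric every two-sided embedded solution of index one has a sequence of doublings. Thus a generic metric has solutions of unbounded genus and area less than twice the width. Their construction needs $\Sigma$ to be nondegenerate, and it perturbs the metric to make the configuration of necks nondegenerate as well.

This leaves open whether a \emph{given} metric of positive Ricci curvature, on a manifold other than the sphere, has solutions of unbounded genus and bounded area. We show that it does.

\medskip\noindent
{\bf Main Theorem:} {\em Every closed three-manifold of positive Ricci curvature contains, for every sufficiently large $\mathfrak g$, an orientable embedded minimal surface of genus $\mathfrak g$ whose area is less than twice the width.}
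\medskip

Such a manifold is diffeomorphic to a spherical space form \cite{H}, hence orientable. The width is the Almgren--Pitts width of its fundamental class. The precise result is the following.

\begin{Theorem}\label{T1}
Assume $\operatorname{Ric}>0$, and let $W$ be the width. There are integers $h\ge0$ and $N_0$ such that for every $N\ge N_0$, equation \eqref{1.1} has an embedded solution $S_N$ with
\begin{equation}\label{1.2}
\operatorname{genus}(S_N)=2h+N-1,\qquad \operatorname{index}(S_N)\ge N,\qquad |S_N|<2W .
\end{equation}
Every subsequential varifold limit of $S_N$ is $2\Sigma$, where $\Sigma$ is an embedded minimal surface of genus $h$, index one and area $W$.
\end{Theorem}

Our second result has no assumption on the metric. Let $\Sigma$ be an embedded minimal surface of genus $h$ and area $W$ which satisfies:
\begin{enumerate}
\item[{\bf (H1)}] $\Sigma$ is unstable;
\item[{\bf (H2)}] $\Sigma$ is the only minimal surface in some $C^{2,\alpha}$ neighborhood $\mathcal U$ of itself;
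\item[{\bf (H3)}] its local homology \cite{GM} is nontrivial: $H_*(\mathcal U^-\cup\{\Sigma\},\mathcal U^-;\mathbb Z_2)\neq0$, where $\mathcal U^-=\{S\in\mathcal U:|S|<W\}$.
\end{enumerate}

\begin{Theorem}\label{T2}
Under {\bf (H1)}--{\bf (H3)}, for every large $N$ equation \eqref{1.1} has an embedded solution $S_N$ satisfying \eqref{1.2}, and $S_N\to2\Sigma$ as varifolds.
\end{Theorem}

\begin{remark}
When $\operatorname{Ric}>0$, embedded solutions of bounded genus form a compact set, by Choi--Schoen \cite{ChS}. By Theorem \ref{T1} there is no such metric for which the solutions of area at most $2W$ form a compact set.
\end{remark}

\begin{remark}
Theorem \ref{T2} places no restriction on the index or the nullity. Since {\bf (H2)} and {\bf (H3)} hold for nondegenerate surfaces, it contains the existence statement of \cite[Theorem 1.1]{CS} in the orientable case. We do not prove the Main Theorem for arbitrary metrics. There the width may be realized by a degenerate stable surface, which our construction does not double.
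\end{remark}

The difficulty caused by degeneracy is the following. The problem reduces to a function $\Phi(t,p)$, where $t\in\R^k$ moves the base surface and $p=(p_1,\dots,p_N)$ gives the positions of the necks. One would like to maximize in $p$. But the maximum is not differentiable in $t$, and a critical point in $t$ may sit at a corner. So we need a min-max in $(t,p)$ together, and then the value of $\Phi$ no longer keeps the necks small and separated. We control them through the \emph{Hessian} instead. Our min-max has at most $k$ parameters for every $N$, so it gives a critical point with at most $k$ positive directions. On the other hand, the interaction between necks is nearly harmonic. We use this to show that if the necks are larger than $e^{-\eps N}$, then neighboring necks produce more than $k$ positive directions.

Several ingredients of the reduction come from earlier work. The singular Jacobi fields \eqref{LD} and the leading term of the area are from \cite{KM}. The energy \eqref{en} is that of \cite{CS}, with $k$ variables added to allow for a kernel, and a separation estimate like Lemma \ref{sep} is also proved there. Penalizing the area by finitely many moments is a device of White \cite{W}. Reductions in supremum norms with a growing number of pieces were developed for semilinear equations by Wei--Yan \cite{WY} and Li--Wei--Xu \cite{LWX}.

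A small number $\eps>0$ is fixed in Section \ref{S3}, and $N$ is always large depending on $\eps$. The constants $c,C$ do not depend on $N$, $t$, $p$ or $\eps$. We write $X\lesssim Y$ if $X\le N^{a}Y$, with $a$ independent of $N,t,p$.

Section \ref{S2} contains the reduction, and Section \ref{S3} solves the reduced problem. The two theorems are deduced in Section \ref{S4}. Appendix A proves the estimates for singular Jacobi fields, and Appendix B lists the results from min-max theory that we use.

\section{Finite Dimensional Reduction}\label{S2}

We fix a set $\cS$ of surfaces with the following property.
\begin{enumerate}
\item[{\bf (S1)}] $\cS$ is a nonempty, smoothly compact set of unstable embedded minimal surfaces of genus $h$ and area $W$. It contains every minimal surface of area $W$ that is $C^{2,\alpha}$ close to one of its members.
\end{enumerate}
For a smooth map $f:M\to\R^k$ and $t\in\R^k$, put
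\[
\m(S)=\int_Sf,\qquad F_t(S)=|S|+\tfrac12|\m(S)-t|^2 .
\]
Each $\Sigma\in\cS$ is a critical point of $F_{\m(\Sigma)}$, with second variation $-\int\phi J\phi+|\int\phi\,\partial_\nu f|^2$.

\begin{Lemma}
One can choose $f$ so that this form is positive definite for every $\Sigma\in\cS$, and $\m$ is injective on $\cS$.
\end{Lemma}

\begin{proof}
For one $\Sigma$, take functions whose normal derivatives are large multiples of the eigenfunctions of $J$ with nonnegative eigenvalue. Positivity is an open condition and is preserved when components are added to $f$. By compactness, finitely many functions suffice for all of $\cS$. Uniqueness in the implicit function theorem then shows that $\m$ is locally injective on $\cS$. So the pairs of distinct surfaces with equal moments form a compact set, and finitely many further components separate them.
\end{proof}

Let $\cK=\m(\cS)$. The implicit function theorem gives a smooth family $\Sigma_t$ of nondegenerate local minimizers of $F_t$, for $t$ in a neighborhood $U$ of $\cK$, with $\Sigma_{\m(\Sigma)}=\Sigma$. Set
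\[
P(t)=F_t(\Sigma_t)\ge|\Sigma_t|,\qquad\text{so that}\qquad \nabla P(t)=t-\m(\Sigma_t).
\]
At a critical point of $P$, the surface $\Sigma_t$ is minimal with area $P(t)$. After shrinking $U$, the critical set of $P$ at level $W$ is therefore $\cK$. The functional $F_t$ is convex on small normal graphs over $\Sigma\in\cS$ when $t$ is near $\m(\Sigma)$. Hence, for such a graph $S$,
\begin{equation}\label{conv}
P(\m(S))\le|S|,\quad\text{and the segment of graphs from $S$ to $\Sigma_{\m(S)}$ has area $\le|S|$.}
\end{equation}

It is convenient to replace $U$ by a closed manifold. Take a proper smooth $\omega\ge0$ on $\R^k$ with zero set $\cK$. Let $\omega_0>0$ be a small regular value both of $\omega$ and of its restriction to the hypersurface $\{P=W\}\setminus\cK$. Let $T$ be the double cover of
\[
\{(t,\sigma)\in U\times\R:\ \omega(t)+\sigma^2=\omega_0\}
\]
given by the choices of a unit normal of $\Sigma_t$. This is a closed $k$-manifold, and we regard $P$ as a function on it. By the choice of $\omega_0$,
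\begin{equation}\label{crit}
\begin{gathered}
\text{the critical points of $P$ on $T$ at level $W$ lie over $\cK$,}\\
\text{and near them $T\to U$ is a local diffeomorphism.}
\end{gathered}
\end{equation}
In Section \ref{S3} we will also assume:
\begin{enumerate}
\item[{\bf (S2)}] for all small $\eta>0$, the \v Cech cohomology $\check H^*(\{P\le W\},\{P\le W-\eta\};\mathbb Z_2)$, computed in $T$, is nonzero.
\end{enumerate}

For doubled surfaces we use the functional $\widehat F_t(S)=|S|+\frac14|\m(S)-2t|^2$. The surface $\Sigma_t$ is minimal for the metric $g_t=(1-\nabla P(t)\cdot f)g$, and expanding the square gives
\begin{equation}\label{Fhat}
\widehat F_t(S)=2P(t)+|S|_{g_t}-2|\Sigma_t|_{g_t}+\tfrac14|\m(S)-2\m(\Sigma_t)|^2 .
\end{equation}
In the rest of this section, in Section \ref{S3} and in Appendix A, $\Sigma$ means $\Sigma_t$, and its geometry is computed in $g_t$. Write $\m(S)=\int_S\tilde f\,dA_{g_t}$, and define
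\[
\psi=\partial_\nu\tilde f|_\Sigma,\qquad \Pi\phi=\psi\cdot\int_\Sigma\psi\phi,\qquad B=-J+\Pi .
\]
For $U$ small, $B\ge c$, and the top eigenvalue of $J$ is at least $c$. Let $G$ be the symmetric kernel of $2\pi B^{-1}$. It is smooth off the diagonal. Near the diagonal, Hadamard's parametrix gives
\begin{equation}\label{green}
G=-U_1\log d+U_2,\qquad U_1=1+O(d^2),
\end{equation}
where $d$ is the distance and $U_1,U_2$ are smooth in $t$ and in the two points. Put
\[
R(x)=U_2(x,x),\qquad \chi=B^{-1}\psi,\qquad \Gamma=\int_\Sigma\psi\otimes\chi .
\]

Given points $p_1,\dots,p_N\in\Sigma$ and numbers $\tau_i>0$, write $r_i=d(\cdot,p_i)$, $d_{ij}=d(p_i,p_j)$, $G_i=G(\cdot,p_i)$, and
\[
\ell_i=\log\frac{2r_i}{\tau_i},\qquad \mu=\sum\tau_i,\qquad \tau=\Big(\sum\tau_i^2\Big)^{1/2}=e^{-L},\qquad \varrho=\tau^{3/4}.
\]
Let $\Omega=\{r_i\ge\varrho\text{ for all }i\}$. We consider the problem
\begin{equation}\label{LD}
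Jv=2\pi\sum\tau_i\delta_{p_i},\qquad v-\tau_i\ell_i\to0\quad\text{at each }p_i .
\end{equation}
Its solutions are the functions $v=y\cdot\chi-\sum\tau_jG_j$, with $y=\int v\psi$, for which $z=(\tau_1,\dots,\tau_N,y)$ is a critical point of $\cE(p,\cdot)$. Here
\begin{equation}\label{en}
\begin{split}
\cE(p,z)={}&(y-\Gamma y)\cdot y+4\pi\sum_i\tau_i\,y\cdot\chi(p_i)-2\pi\sum_{i\ne j}\tau_i\tau_jG(p_i,p_j)\\
&-2\pi\sum_i\tau_i^2\Big(R(p_i)+\log\frac2{\tau_i}+\frac12\Big).
\end{split}
\end{equation}
Since $z\cdot\partial_z\cE=2\cE+2\pi\tau^2$, the critical value is $-\pi\tau^2$.

We call $(t,p)$ \emph{admissible} if $d_{ij}>N^{-7}$ for $i\neq j$ and \eqref{LD} has a solution with
\[
L>\eps N,\qquad \tau_i>N^{-2}\mu\ \text{ for all }i,\qquad v>0\ \text{ on }\Omega .
\]
In particular, positive powers of $\tau$ absorb all powers of $N$. We call $(t,p)$ \emph{interior} if moreover $\omega(t)\le\omega_0$, $d_{ij}\ge N^{-6}$ and $L\ge2\eps N$. By Lemma \ref{A3}, the solution is unique and smooth in $(t,p)$. We put
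\[
E(t,p)=\cE(p,z(t,p))=-\pi\tau^2 .
\]
Derivatives in $(t,p)$ are taken in fixed local trivializations of the family $\Sigma_t$.

\begin{Proposition}\label{red}
There is a smooth family of embedded surfaces $S(t,p)$ of genus $2h+N-1$, defined for admissible $(t,p)$, such that $\Phi(t,p)=\widehat F_t(S(t,p))$ has the following properties at interior points.
\begin{enumerate}
\item[(a)] $\Phi=2P+E+\cR$, where $|\cR|+|D\cR|+|D^2\cR|\le\tau^{9/4}$.
\item[(b)] If $D\Phi=0$, then $S(t,p)$ is minimal for $g$, with area $\Phi(t,p)$ and index at least $N$.
\end{enumerate}
The varifold distance from $S(t,p)$ to $2\Sigma_t$ tends to zero uniformly as $N\to\infty$.
\end{Proposition}

\begin{proof}
{\bf Step 1.} We construct an approximate solution. Use Fermi coordinates $(x,x_3)$ over $\Sigma$, with normal coordinates $x$ near each $p_i$. Let $\tilde v=\tau_i\arccosh(r_i/\tau_i)$ for $\tau_i\le r_i\le\varrho$, and $\tilde v=v$ where all $r_i\ge2\varrho$. In between, interpolate with a fixed cutoff function of $r_i/\varrho$. Put
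\[
S_0=\{x_3=\pm\tilde v\}.
\]
This surface is embedded and has genus $2h+N-1$. On the $i$-th neck we use the polar angle $\theta$ and the coordinate $s$ which has the sign of $x_3$ and satisfies $r_i=\tau_i\cosh s$. We choose the normal that points away from $\Sigma$ on the two sheets.

Let $\rho$ be a smoothing of $\min(r_1,\dots,r_N,N^{-8})$. H\"older norms on $S_0$ refer to the metric $\hat g=\rho^{-2}g_t|_{S_0}$. It has bounded geometry and total area $\lesssim1$. Lemma \ref{A1} gives
\begin{equation}\label{match}
\begin{gathered}
\rho^j|\nabla^j\tilde v|\lesssim\tau\quad\text{on }\Omega,\\
r_i^j\big|\nabla^j\big(v-\tau_i\arccosh(r_i/\tau_i)\big)\big|\lesssim\tau r_i+\tau^3r_i^{-2}\quad\text{for }\varrho\le r_i\le N^{-8}.
\end{gathered}
\end{equation}

For $r_i\le\varrho$ the surface is a Euclidean catenoid in our coordinates. Along it, $g_t$ is Euclidean up to $O(|x_3|+r_i^2)\lesssim\tau$, and has bounded derivatives. So $|H|\lesssim1$ and $\rho^2|H|\lesssim\tau^{3/2}$ there. Over $\Omega$, the mean curvature of the sheets is
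\[
-J\tilde v+O\big((|\tilde v|+|\nabla\tilde v|)^2+(|\tilde v|+|\nabla\tilde v|^2)|\nabla^2\tilde v|\big).
\]
By \eqref{LD} and \eqref{match}, again $\rho^2|H|\lesssim\tau^{3/2}$. The same bounds hold for derivatives in $\hat g$. In the moments, the terms linear in $\tilde v$ cancel between the two sheets, and the necks have area $\lesssim\varrho^2$. Therefore
\begin{equation}\label{err}
\|\rho^2H\|_{C^{0,\alpha}}+|\m(S_0)-2\m(\Sigma)|\lesssim\tau^{3/2}.
\end{equation}

Next we compute the area, up to errors $\lesssim\tau^{5/2}$. The catenoid $\{r_i\le\varrho\}$ contributes
\[
2\pi\varrho^2+2\pi\tau_i^2\log(2\varrho/\tau_i)-\pi\tau_i^2 .
\]
The area density of a sheet is $1+\frac12(|\nabla\tilde v|^2-q\tilde v^2)+O(|\tilde v|^3+|\tilde v||\nabla\tilde v|^2+|\nabla\tilde v|^4)$. So the two sheets contribute
\[
2|\Omega|+\int_\Omega(|\nabla v|^2-qv^2)=2|\Omega|-2\pi\sum\tau_i^2\log(2\varrho/\tau_i),
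\]
by an integration by parts. With \eqref{Fhat} and \eqref{err}, this gives
\begin{equation}\label{area}
|\widehat F_t(S_0)-2P-E|\lesssim\tau^{5/2}.
\end{equation}

\medskip\noindent
{\bf Step 2.} We solve the linear problem. Let $S_\phi$ be the normal graph of $\phi$ over $S_0$. Let $\cN(\phi)$ be the $L^2(\hat g)$ gradient of $\phi\mapsto\widehat F_t(S_\phi)$, and let $\mathcal L=\cN'(0)$. Fix a nonzero even bump function $\zeta_0\ge0$ supported in $(-1,1)$. Define $Z_{i,1},Z_{i,2}$ on the $i$-th neck by
\[
(Z_{i,1},Z_{i,2})\,dA_{\hat g}=\zeta_0(s)(\cos\theta,\sin\theta)\,ds\,d\theta .
\]
We claim that for every $\xi\in C^{0,\alpha}(S_0)$ the problem
\begin{equation}\label{lin}
\mathcal L\phi=\xi+\sum b_{i,a}Z_{i,a},\qquad \int\phi Z_{i,a}\,dA_{\hat g}=0
\end{equation}
has a unique solution, and that $\|\phi\|_{C^{2,\alpha}}+|b|\lesssim\|\xi\|_{C^{0,\alpha}}$.

Rescale by $\rho^{-1}$ near each point. By \eqref{Fhat}, \eqref{match} and \eqref{err}, the operator $\mathcal L$ agrees with the following two models, up to errors of norm $\lesssim\tau^{1/4}$. Where $r_i\le4\tau^{1/2}$ it is
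\[
-\mathcal L_c,\qquad \mathcal L_c=\partial_s^2+\partial_\theta^2+2\sech^2s .
\]
Over $\Omega$, write $\phi=\phi_e\pm\phi_o$ on the two sheets. There it is
\[
\rho^2(-J\phi_e\pm B\phi_o).
\]
The operator $\Pi$ in $B$ comes from the last term of \eqref{Fhat}. The necks contribute $\lesssim\tau$ to this nonlocal term.

Let $\|\xi\|_{C^{0,\alpha}}=1$. Let $\zeta_i$ be a cutoff equal to $1$ for $r_i\le2\tau^{1/2}$ and to $0$ for $r_i\ge3\tau^{1/2}$. We first solve, on the infinite cylinder,
\[
-\mathcal L_c\phi_i=\zeta_i\xi+\zeta_0(s)(b_{i,1}\cos\theta+b_{i,2}\sin\theta).
\]
The angular mean satisfies an ODE with homogeneous solutions $\tanh s$ and $s\tanh s-1$. So it has a solution bounded by $C(1+s^2)$. On bounded H\"older functions with zero angular mean, $\mathcal L_c$ is a compact perturbation of the invertible operator $\partial_s^2+\partial_\theta^2$. Its kernel and cokernel there are spanned by $\sech s\cos\theta$ and $\sech s\sin\theta$. Thus there are bounded $b_{i,a}$ and a solution $\phi_i$ which satisfies the orthogonality conditions. Since $|s|\le CN$ on the support of $\zeta_i$, the function $\sum\zeta_i\phi_i$ has norm $\lesssim1$. Subtracting it reduces \eqref{lin}, up to an error $\lesssim\tau^{1/4}$, to a right-hand side $\xi'$ of norm $\lesssim1$ which vanishes where $\rho\le2\tau^{1/2}$.

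Write $\xi'=\xi_e\pm\xi_o$. Put $\phi_o=B^{-1}(\rho^{-2}\xi_o)$. Let $(\phi_e,c_i)$ be given by Lemma \ref{A2} with source $-\rho^{-2}\xi_e$ and $a_i=0$. By that lemma, \eqref{pot} and Schauder estimates, both functions have norm $\lesssim1$ over $\Omega$. On $\varrho\le r_i\le2\varrho$ they differ by $\lesssim\tau^{1/4}$ in $C^{2,\alpha}$ from $\phi_o(p_i)$ and $c_i(\ell_i-1)$ respectively. On these annuli we glue $\phi_e\pm\phi_o$ to
\[
c_i(s\tanh s-1)+\phi_o(p_i)\tanh s .
\]
This function lies in the kernel of $\mathcal L_c$ and is orthogonal to the $Z_{i,a}$. We have now solved \eqref{lin} up to an error $\lesssim\tau^{1/4}$. Iteration gives an exact solution with the stated bound. Since the problem has Fredholm index zero, the solution is unique.

\medskip\noindent
{\bf Step 3.} We solve the nonlinear problem. By \eqref{err}, $\|\cN(0)\|\lesssim\tau^{3/2}$. After rescaling, the mean curvature of $S_\phi$ is a uniformly smooth function of the $2$-jet of $\phi/\rho$, and $\rho\gtrsim\tau$. Therefore
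\begin{equation}\label{higher}
\|D^l\cN(\phi)\|\lesssim\tau^{1-l}\qquad\text{for }l\ge1,\quad\|\phi\|_{C^{2,\alpha}}\le\tau^{5/4}.
\end{equation}
The contraction principle gives a unique solution in this ball of
\begin{equation}\label{nonlin}
\cN(\phi)=\sum b_{i,a}Z_{i,a},\qquad\int\phi Z_{i,a}\,dA_{\hat g}=0,
\end{equation}
and $\|\phi\|_{C^{2,\alpha}}+|b|\lesssim\tau^{3/2}$. Set $S(t,p)=S_\phi$. By uniqueness it does not depend on the frames at the $p_i$ or on the normal of $\Sigma$, and it is smooth in $(t,p)$. It is embedded, because $v\gtrsim\tau$ on $\Omega$ and $\tau_i\gtrsim\tau$. The assertion on varifolds follows from \eqref{match}. Also $|\widehat F_t(S_\phi)-\widehat F_t(S_0)|\lesssim\tau^3$, so $|\cR|\lesssim\tau^{5/2}$ by \eqref{area}.

\medskip\noindent
{\bf Step 4.} We differentiate in $\lambda=(t,p)$. Work on the ball of radius $N^{-a}$ about an interior point provided by Lemma \ref{A3}. Identify the surfaces $\Sigma_t$ by diffeomorphisms which respect the normal coordinates on $\{r_i\le N^{-8}\}$ and have all derivatives $\lesssim1$. Lift them to the surfaces $S_0$, and modify them on $\{r_i\le N^{-8}\}$ so that they respect $(s,\theta)$ on $\{r_i\le N^{-9}\}$.

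Under these identifications, the functions $\log\tau_i$, $\log\rho$ and $\tilde v/\tau$ (the last over $\Omega$) have $\lambda$-derivatives of every order $\lesssim1$, in every $C^j(\hat g)$ norm. So do the coefficients of $g_t$ in the moving Fermi coordinates. Hence $\|\partial_\lambda^j\cN(0)\|\lesssim1$, and \eqref{higher} also holds for $\partial_\lambda^jD^l\cN$.

We use interpolation in the following form. Suppose that $\|X\|\lesssim\tau^\gamma$ on the ball, and $\|\partial_\lambda^jX\|\lesssim1$ for every $j$. Then on the half ball $\|\partial_\lambda^jX\|\le\tau^{\gamma'}$, for each fixed $j$ and $\gamma'<\gamma$. This is the Landau--Kolmogorov inequality along segments.

It gives $\|\partial_\lambda^j\cN(0)\|\le\tau^{5/4}$. Differentiating \eqref{nonlin} and using Step 2, we obtain inductively $\|\partial_\lambda^j\phi\|+|\partial^j_\lambda b|\lesssim\tau^{5/4}$. So all derivatives of $\Phi$, and hence of $\cR$, are $\lesssim1$. A second interpolation proves (a).

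For (b), move $p_i$ in the $a$-th coordinate direction $e_a$. On the support of $Z_{j,a'}$, the surface $S(t,p)$ moves with velocity $\delta_{ij}e_a$, up to an error $\lesssim\tau$. Its normal there differs from that of the catenoid by $\lesssim\tau^{1/2}$. By \eqref{nonlin},
\[
\Big|\partial_{p_i^a}\Phi+\pi b_{i,a}\int\zeta_0(s)\sech s\,ds\Big|\lesssim\tau^{1/2}|b| .
\]
If $D\Phi=0$, it follows that $b=0$, so $S=S(t,p)$ is a critical point of $\widehat F_t$. Then $0=\partial_t\Phi=2t-\m(S)$. Hence $S$ is minimal for $g$ and $|S|=\Phi$. Finally, each of the $N$ disjoint regions $\{|s|\le2\}$ is, after rescaling, $C^2$ close to a strictly unstable piece of the catenoid. This gives the bound on the index.
\end{proof}

\section{Solving the finite dimensional problem}\label{S3}

The aim of this section is the following statement.

\begin{Proposition}\label{main}
Assume {\bf (S1)} and {\bf (S2)}. For every large $N$ there is an embedded minimal surface $S_N$ in $(M,g)$ which satisfies \eqref{1.2}. Every subsequential varifold limit of $S_N$ is twice a member of $\cS$.
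\end{Proposition}

Let $\cY$ be the manifold of pairs $(x,p)$ such that $x\in T$ lies over $t$, the pair $(t,p)$ is admissible, $d_{ij}>N^{-6}$ and $L>2\eps N$. We penalize its boundary with two smooth functions.
\begin{itemize}
\item $\beta$ is convex and nonincreasing on $(N^{-6},\infty)$. It vanishes on $[2N^{-6},\infty)$ and tends to $+\infty$ at $N^{-6}$.
\item $\Theta$ is defined on $(-\pi e^{-4\eps N},0]$ and has $\Theta'\ge1$. It is the identity on $[-\pi e^{-6\eps N},0]$ and tends to $-\infty$ at the left endpoint.
\end{itemize}
On $\cY$ define
\[
\Psi=2P+\Theta(E)+\cR-\sum_{i<j}\beta(d_{ij}).
\]
Its superlevel sets are compact, by Lemma \ref{A3}. It equals $\Phi$ where $d_{ij}\ge2N^{-6}$ and $L\ge3\eps N$. By Proposition \ref{red} and Lemma \ref{A1},
\begin{equation}\label{below}
\Psi\le2P-\tau^2\le2P-e^{-CN}.
\end{equation}

\begin{Lemma}\label{sep}
At a critical point of $\Psi$, we have $d_{ij}>2N^{-6}$ for all $i\neq j$.
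\end{Lemma}

\begin{proof}
Suppose that $d_{12}=\min d_{ij}\le2N^{-6}$. Move all the points along the vector field
\[
X=\zeta(r_1)\nabla\sqrt{r_1^2+d_{12}^2},
\]
where $\zeta$ cuts off at a small fixed radius. The square root is convex near $p_1$. So $|X|\le1$ and $\langle\nabla_eX,e\rangle\ge-C|e|^2$ everywhere. Hence $\dot d_{ij}\ge-Cd_{ij}$ for nearby points, while $\dot d_{12}=1/\sqrt2$. Since $\partial_z\cE=0$ and $|y|\le C\mu$, formulas \eqref{green} and \eqref{en} give
\[
\dot E\ge c\,\frac{\tau_1\tau_2}{d_{12}}-C\mu^2\ge(cN^2-C)\mu^2\ge\tau^2 .
\]
By convexity $|\beta'(d_{ij})|\le|\beta'(d_{12})|$, so
\[
-\sum_{i<j}\beta'(d_{ij})\dot d_{ij}\ge|\beta'(d_{12})|\big(1/\sqrt2-CN^{-4}\big)\ge0 .
\]
As $|\dot{\cR}|\lesssim\tau^{9/4}$, we get $\dot\Psi>0$, a contradiction.
\end{proof}

\begin{Lemma}\label{size}
There is $\eps_0>0$ such that the following holds for $\eps\le\eps_0$ and $N$ large. At a critical point of $\Psi$ with $L\le3\eps N$, the Hessian of $\Psi$ has at least $k+1$ positive eigenvalues.
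\end{Lemma}

\begin{proof}
Fix $x\in T$, and use normal coordinates at each $p_i$. We first keep $z$ fixed too. Consider the matrix with $2\times2$ blocks
\[
Q_{ij}=(\tau_i\tau_j)^{-1}\partial_{p_i}\partial_{p_j}\cE .
\]
For $i\neq j$, the block $Q_{ij}$ is $-4\pi$ times the mixed second derivative of $G$. By \eqref{green}, $|Q_{ij}|\le Cd_{ij}^{-2}$, and $|Q_{ij}|\ge cd_{ij}^{-2}$ when $d_{ij}$ is small. For the diagonal blocks, put $u_i=v+\tau_iG_i$. Then
\[
Q_{ii}=4\pi\tau_i^{-1}\nabla^2u_i(p_i)-2\pi\nabla^2R(p_i).
\]
Near $p_i$ we have $Ju_i=\tau_i\Pi G_i=O(\tau_i)$, and $u_i(p_i)=\tau_i(\log(2/\tau_i)+R(p_i))$. Since $\log(2/\tau_i)\le2L$, it follows that
\begin{equation}\label{trace}
|\operatorname{tr}Q_{ii}|\le CL\le C\eps N .
\end{equation}

Let $d_i=\min_{j\ne i}d_{ij}$. The discs of radius $d_i/2$ about the $p_i$ are disjoint, so $d_i\le CN^{-1/2}$ for at least half of the indices. Also $d_i>N^{-6}$. Hence there is $\delta\le CN^{-1/2}$ such that $\delta\le d_i\le2\delta$ for at least $cN/\log N$ indices. The corresponding points are $\delta$-separated. Given a large constant $\Lambda$, we can therefore choose $2k+2$ of them at mutual distances at least $\Lambda\delta$. Pair each with a nearest neighbor.

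The $4\times4$ submatrix of $Q$ belonging to one pair has norm at least $c\delta^{-2}$. By \eqref{trace}, its trace is at least $-C\eps N\ge-C\eps\delta^{-2}$. If $\eps_0$ is small, its largest eigenvalue is thus at least $c'\delta^{-2}$. The blocks joining different pairs have norm at most $C(\Lambda\delta)^{-2}$. So for $\Lambda$ large, $Q\ge c'\delta^{-2}/2>1$ on the span of the $2k+2$ top eigenvectors. Because $\tau_i>N^{-2}\mu$, the matrix $\cE_{pp}-N^{-4}\mu^2I$ has at least $2k+2$ positive eigenvalues.

Now $E_{pp}=\cE_{pp}-\cE_{pz}\cE_{zz}^{-1}\cE_{zp}$. Let $n_+$ count positive eigenvalues. The inertia formula for Schur complements gives
\[
n_+(E_{pp}-N^{-4}\mu^2I)+n_+(\cE_{zz})=n_+\begin{pmatrix}\cE_{pp}-N^{-4}\mu^2I&\cE_{pz}\\ \cE_{zp}&\cE_{zz}\end{pmatrix}\ge2k+2 .
\]
By Lemma \ref{A3}, $n_+(\cE_{zz})\le k$. Hence $E_{pp}\ge N^{-4}\tau^2$ on a subspace of dimension $k+2$. By Lemma \ref{sep}, the terms $\beta(d_{ij})$ vanish near our point, so
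\[
\Psi_{pp}=\Theta'E_{pp}+\Theta''E_p\otimes E_p+\cR_{pp}.
\]
This is positive definite on the intersection of that subspace with $\ker E_p$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{main}]
Fix a small $\eta>0$. By {\bf (S2)} and duality in the closed $k$-manifold $T$, the pair
\[
(\{P>W-\eta\},\{P>W\})
\]
has nonzero homology in some degree at most $k$. So it is not $k$-connected. Thus for some $0\le j\le k$ there is a smooth map of $(D^j,\partial D^j)$ into this pair which cannot be deformed into $\{P>W\}$, within $\{P>W-\eta\}$ and relative to $\partial D^j$. We use a disc rather than a cycle because the family $\Sigma_t$ is trivial over it.

Take $\eps=\min(\eps_0,\eps_1)$, with $\eps_1$ given by Lemma \ref{A4} for this disc. For large $N$, that lemma lifts the disc to a map $\gamma_0:D^j\to\cY$ along which $\Psi=\Phi=2P+o(1)$. In particular $\Psi\circ\gamma_0>2W-2\eta$ on $D^j$, and $\Psi\circ\gamma_0>2W$ on $\partial D^j$. Define
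\[
c_N=\sup_\gamma\min_{D^j}\Psi\circ\gamma,
\]
where $\gamma$ is homotopic to $\gamma_0$ in $\{\Psi>2W-2\eta\}$, relative to $\partial D^j$. By \eqref{below}, such homotopies project into $\{P>W-\eta\}$. So every $\gamma$ passes through a point with $P\le W$, and
\[
2W-2\eta<c_N\le2W-e^{-CN}.
\]
By Proposition \ref{B2}, $\Psi$ has a critical point $(x,p)$ at level $c_N$ with at most $j\le k$ positive eigenvalues. Lemmas \ref{sep} and \ref{size} show that $\Psi=\Phi$ near this point.

The difference $\Phi-2P$ tends to zero in $C^1$. Therefore
\[
|dP(x)|=o(1),\qquad W-\eta<P(x)\le W+o(1).
\]
By \eqref{crit}, $x$ is as close as we wish to the points over $\cK$, once $\eta$ is small and $N$ is large. There $T\to U$ is a local diffeomorphism. Hence $(t,p)$ is an interior critical point of $\Phi$. By Proposition \ref{red}, $S(t,p)$ is a minimal surface of area $c_N$ which satisfies \eqref{1.2}. Letting $\eta\to0$ sufficiently slowly with $N$, we obtain the assertion on the limits.
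\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}\label{S4}

It remains to verify {\bf (S1)} and {\bf (S2)}.

\begin{proof}[\bf Proof of Theorem \ref{T1}]
We use Proposition \ref{B1}. By (i), there is an embedded minimal surface $\Sigma$ of area $W$. For any such surface, let $\Sigma^s$ be the sweepout in (iii).

Every such $\Sigma$ has index one. It is unstable because $\operatorname{Ric}>0$. Suppose that the second variation were negative on the plane spanned by the first two eigenfunctions. A small half circle in this plane would join $\Sigma^{-s}$ to $\Sigma^{s}$ through graphs of area less than $W$. Inserting it in the sweepout would contradict (ii).

By (iv), the embedded minimal surfaces of area $W$ therefore form a compact set. Let $\cS$ consist of those with the same genus $h$ as a fixed member $\Sigma$. Then {\bf (S1)} holds.

A point of $T$ determines a surface $\Sigma_t$ with a unit normal, and so the region of $M$ behind it. On $\{P<W\}\subset T$, define $\iota=1$ if this region can be joined to the empty set by a continuous family, in the sense of Appendix B, with all areas less than $W$. Put $\iota=0$ otherwise. Since $|\Sigma_t|\le P(t)$, the function $\iota$ is locally constant.

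For small $s_0$, lift the path $\m(\Sigma^s)$, $|s|\le s_0$, to $T$, with the normal pointing towards increasing $s$. By \eqref{conv}, the path lies in $\{P\le W\}$, and its ends lie in $\{P\le W-\eta\}$ for all small $\eta$. Also by \eqref{conv}, the surfaces $\Sigma_t$ at the ends are joined to $\Sigma^{\pm s_0}$ through surfaces of area less than $W$. So $\iota=1$ at $s=-s_0$. At $s=s_0$ we have $\iota=0$, since otherwise some sweepout would contradict (ii).

Thus the restriction of $\iota$ to $\{P\le W-\eta\}$ has no locally constant extension to $\{P\le W\}$. Its coboundary is a nonzero class in $\check H^1$ of this pair. This proves {\bf (S2)}, and Proposition \ref{main} applies.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
Take $\cS=\{\Sigma\}$, which satisfies {\bf (S1)}, and let $t_0=\m(\Sigma)$. Consider the maps $S\mapsto\m(S)$ and $t\mapsto\Sigma_t$. By \eqref{conv}, they are maps between the germs of the pairs
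\[
(\mathcal U^-\cup\{\Sigma\},\,\mathcal U^-)\qquad\text{and}\qquad(\{P<W\}\cup\{t_0\},\,\{P<W\}).
\]
Moreover $S\mapsto\Sigma_{\m(S)}$ is homotopic to the identity as a map of pairs. So {\bf (H3)} implies that the local homology of $P$ at $t_0$ is nonzero.

By {\bf (H2)} and \eqref{crit}, the only critical points of $P$ on $T$ with value near $W$ are the finitely many lifts of $t_0$. For small $\eta$, the set $\{P\le W\}$ is then a deformation retract of $\{P\le W+\eta\}$. The homology of the pair in {\bf (S2)} is the sum of the local homologies of these lifts. Hence {\bf (S2)} holds, and Proposition \ref{main} applies.
\end{proof}

\section*{Appendix A}
\renewcommand{\thesection}{A}\setcounter{Lemma}{0}\setcounter{equation}{0}

Here we study \eqref{LD}. Two standard facts are used. First, an $H^1$ function defined outside discs whose doubles are disjoint extends across them, with its Dirichlet integral increased by a bounded factor. Second, the mean of $u\in H^1(\Sigma)$ on a circle of small radius $r$ differs from its mean $\bar u$ on $\Sigma$ by at most $C|\log r|^{1/2}\|\nabla u\|_{L^2}$.

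\begin{Lemma}\label{A1}
For an admissible solution,
\[
|y|\le C\mu,\qquad L\le CN,\qquad\tau_i\ge N^{-3/2}\mu,\qquad\tau\lesssim v\lesssim\tau\ \text{ on }\Omega,
\]
and
\begin{equation}\label{exp}
r_i^j|\nabla^j(v-\tau_i\ell_i)|\le C_jN^7\mu\,r_i\qquad\text{for }r_i\le N^{-8}.
\end{equation}
\end{Lemma}

\begin{proof}
Testing \eqref{LD} with the positive first eigenfunction $\phi_1$ of $J$ gives $c\mu\le\int v\phi_1\le C\mu$. We have $|y|\le C\|v\|_{L^1}$ and $\|v\|_{L^2}\le C(|y|+\mu)$. Since $v>0$ on $\Omega$ and $|\Sigma\setminus\Omega|=o(1)$, it follows that $|y|\le C\mu$ and $\int_\Omega v\ge c\mu$.

Now \eqref{exp} follows from \eqref{green}. Since $G\ge-C$, we also get $v\le C\mu$ and $\tau_i\log(2/\tau_i)\le C\mu$. Summing over $i$ gives $L\le CN$.

Let $u=\log v$. Let $\zeta$ be the logarithmic cutoff equal to $0$ off $\Omega$, and to $1$ where all $r_i\ge\tau^{1/2}$. Multiplying $Jv=0$ by $\zeta^2/v$ gives
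\[
\int\zeta^2|\nabla u|^2\le4\int|\nabla\zeta|^2+C\le CN/L+C\le C/\eps .
\]
Extend $u$ from $\{\zeta=1\}$ to $\Sigma$. By the Moser--Trudinger inequality, $c\mu\le\int e^u\le C_\eps e^{\bar u}$. So the mean of $u$ on the circle $r_i=N^{-10}$ is at least $\log\mu-C_\eps\sqrt{\log N}$. On this circle $v\le CN\tau_i$, by \eqref{exp}. Hence
\[
\tau_i\ge cN^{-1}e^{-C_\eps\sqrt{\log N}}\mu\ge N^{-3/2}\mu .
\]

Finally, \eqref{exp} gives $v\ge\tau_i$ for $\varrho\le r_i\le N^{-10}$. Any other point of $\Omega$ is joined to such an annulus by a Harnack chain of $O(\log N)$ discs, placed along a shortest geodesic to the nearest $p_i$. So $v\gtrsim\tau$ on $\Omega$.
\end{proof}

\begin{Lemma}\label{A2}
Fix an admissible solution. Suppose that $|\xi|\le Y\max(\rho,\tau^{1/2})^{-2}$ on $\Sigma$ and that $|a_i|\le Y$. Then the problem
\[
J\phi=\xi+2\pi\sum c_i\delta_{p_i},\qquad\phi-c_i(\ell_i-1)\to a_i\quad\text{at }p_i
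\]
has a unique solution $(\phi,c_i)$. It satisfies $|\int\phi\psi|+\max|c_i|+\sup_\Omega|\phi|\lesssim Y$. For $r_i\le4\varrho$, the remainder $e_i=\phi-c_i(\ell_i-1)-a_i$ satisfies $|e_i|+r_i|\nabla e_i|\lesssim\tau^{1/4}Y$.
\end{Lemma}

\begin{proof}
A solution has the form $\phi=y'\cdot\chi-\sum c_jG_j-B^{-1}\xi$, with $y'=\int\phi\psi$. The problem is thus a square linear system for $(c,y')$, and it is enough to prove the estimates. By \eqref{green},
\begin{equation}\label{pot}
\|\xi\|_{L^1}+|B^{-1}\xi|+\tau^{1/2}|\nabla B^{-1}\xi|\lesssim Y .
\end{equation}
Put $X=|y'|+\max|c_i|$. All the stated bounds hold with $X+Y$ in place of $Y$. So we must show that $X\lesssim Y$.

The quotient $w=\phi/v$ satisfies $\operatorname{div}(v^2\nabla w)=v\xi$ on $\Omega$. Hence
\[
\int_\Omega v^2|\nabla w|^2+\sum_i\int_{r_i=\varrho}w\,(v\partial_r\phi-\phi\,\partial_rv)=-\int_\Omega\xi\phi .
\]
By \eqref{exp}, up to an error $\lesssim\tau^{1/4}(X+Y)^2$, the $i$-th boundary integral is
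\[
2\pi(c_i-a_i)\Big(c_i-\frac{c_i-a_i}{\log(2\varrho/\tau_i)}\Big)\ge c_i^2-Ca_i^2 .
\]
Therefore
\[
\int_\Omega v^2|\nabla w|^2+\sum c_i^2\lesssim Y(X+Y)+\tau^{1/4}X^2=:D .
\]
In particular $\tau^2w^2\lesssim D$ on $\partial\Omega$, and $\tau^2\|\nabla w\|_{L^2(\Omega)}^2\lesssim D$. Extend $w$ to $\Sigma$. The estimate for circle means and the Poincar\'e inequality give $\|\phi\|_{L^2(\Omega)}^2\lesssim D$. Since $\int_{\Sigma\setminus\Omega}|\phi|\lesssim\tau(X+Y)$, we get $X^2\lesssim D$. Hence $X\lesssim Y$.
\end{proof}

\begin{Lemma}\label{A3}
\begin{enumerate}
\item[(a)] At an admissible solution, $\|\cE_{zz}^{-1}\|\lesssim1$, and $\cE_{zz}$ has at most $k$ positive eigenvalues.
\item[(b)] An admissible pair has only one admissible solution. The admissible pairs form an open set on which this solution is smooth. The interior pairs form a compact set.
\item[(c)] For some $a$, the ball of radius $N^{-a}$ about an interior pair is admissible. On it, the $\tau_i$ change by at most a factor $2$, and the derivatives of each order of $\log\tau_i$ and $y/\tau$ are $\lesssim1$.
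\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Suppose that $\cE_{zz}(c,y')=(4\pi a,2b)$. Then $\phi=y'\cdot\chi-\sum c_jG_j$ solves the problem of Lemma \ref{A2} with $\xi=-b\cdot\psi$, and $y'=b+\int\phi\psi$. This bounds the inverse.

The block of $\cE_{zz}$ in the variables $\tau_i$ is $-4\pi$ times a matrix with off-diagonal entries $G(p_i,p_j)$ and diagonal entries at least $L-C$. Replace each point by the uniform probability measure on the disc of radius $N^{-10}$ about it. The matrix of mutual $G$-energies of these measures is nonnegative, since $B>0$. Its off-diagonal entries are $G(p_i,p_j)+O(N^{-3})$, and its diagonal entries are $O(\log N)$. So the block is negative definite, and $n_+(\cE_{zz})\le k$.

(b) and (c). Freeze the scale $\tau$ at a given solution. In the variables $(\log\tau_i,y/\tau)$ and $(t,p)$, the map $\tau^{-1}\partial_z\cE$ has derivatives of each order $\lesssim1$. By (a), the implicit function theorem gives a smooth solution, with these derivative bounds, on a ball of radius $N^{-a}$. It is unique in a neighborhood of the same kind. Along a path of solutions, $v$ stays positive on $\partial\Omega$ by \eqref{exp}, and hence on $\Omega$ by the strong maximum principle. With the bounds of Lemma \ref{A1}, this proves openness, compactness and (c).

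Let $v,v'$ be two admissible solutions for the same pair, and let $\varrho_0=\max(\tau,\tau')^{3/4}$. On the set where all $r_i\ge\varrho_0$, the quotient $v'/v$ attains its maximum on some circle $r_i=\varrho_0$. At that point $\partial_r\log(v'/v)\le0$. By \eqref{exp}, this gives $1/\ell_i'-1/\ell_i\lesssim\varrho_0$, that is, $\log(\tau_i'/\tau_i)\lesssim\varrho_0$. Since $s\mapsto s\log(2\varrho_0/s)$ is increasing for $s\ll\varrho_0$, we conclude that $\max(v'/v)-1\lesssim\varrho_0$. The same holds with $v$ and $v'$ exchanged. So the two solutions are exponentially close in the variables above, and they coincide.
\end{proof}

\begin{Lemma}\label{A4}
For every smooth map $D^j\to U$ there is $\eps_1>0$ with the following property. For $\eps\le\eps_1$ and $N$ large, the map lifts continuously to admissible pairs with $d_{ij}\ge cN^{-1/2}$ and $L>3\eps N$. Here $c$ may depend on the map.
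\end{Lemma}

\begin{proof}
Trivialize the family $\Sigma_t$ over the disc. On one fiber choose $N$ points which are $cN^{-1/2}$-separated and equidistribute as $N\to\infty$. Transport them to the other fibers. Then $\nu_N=\frac1N\sum\delta_{p_i}$ converges to $\sigma\,dA$, with $\sigma$ smooth and positive. Everything below is uniform on the disc.

The top eigenvalue of $J-2\pi\kappa\sigma$ is positive at $\kappa=0$ and decreases to $-\infty$. So there are $\kappa_0>0$ and $w_0>0$ with
\begin{equation}\label{cont}
Jw_0=2\pi\kappa_0\sigma w_0,\qquad\int w_0=1 .
\end{equation}
We seek a solution of \eqref{LD} in the form
\[
\tau_i=\frac\kappa N e^{-N/\kappa}w(p_i),\qquad y=e^{-N/\kappa}\hat y .
\]
Put $G^N=\min(G,\log N)$, which equals $G$ at pairs of distinct points $p_i$. The equation $\partial_z\cE=0$ holds provided that $\int w=1$ and
\begin{gather*}
\hat y-\Gamma\hat y+2\pi\kappa\int\chi w\,d\nu_N=0,\\
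w=\hat y\cdot\chi-\kappa\int G^N(\cdot,x)w(x)\,d\nu_N(x)+\frac\kappa N\,w\Big(\log\frac{\kappa w}2-R\Big).
\end{gather*}
For $w$ in a bounded subset of $C^{1/4}$, the last integral is bounded in $C^{1/2}$, by the separation of the points. It converges uniformly, and hence in $C^{1/4}$, to $\int G(\cdot,x)w\sigma\,dA$.

The limiting system is equivalent to \eqref{cont}, with $\hat y=\int w\psi$. Its linearization has index zero. It is injective, because the top eigenvalue is simple and has nonzero derivative in $\kappa$. Compose the system with the inverse of this linearization. We obtain a fixed point problem which preserves a ball of radius $o(1)$ about the limiting solution in $C^{1/4}\times\R^{k+1}$. In the uniform topology this ball is compact and the map is continuous. Schauder's theorem gives a solution.

For this solution, $\tau_i$ is comparable to $\mu/N$, and $L=N/\kappa_0+o(N)$. Where all $r_i\ge C/N$, we have $e^{N/\kappa}v=w_0+o(1)>0$. Where $\varrho\le r_i\le C/N$, we have $v=\tau_i\ell_i+O(\mu/N)>0$. Thus we may take $\eps_1=1/(4\max\kappa_0)$.
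\end{proof}

\section*{Appendix B}
\renewcommand{\thesection}{B}\setcounter{Lemma}{0}\setcounter{equation}{0}

We state the results that we quote from min-max theory. By a \emph{continuous family} we mean a generalized smooth family in the sense of \cite[Definition 2.1]{Z} whose members bound regions varying continuously in volume. Its members are smooth away from finitely many points, need not be connected, and have continuously varying area. It is a \emph{sweepout} if the regions go from $\emptyset$ to $M$.

\begin{Proposition}\label{B1}
Let $M$ be a closed oriented three-manifold with $\operatorname{Ric}>0$ and width $W$.
\begin{enumerate}
\item[(i)] Some connected orientable embedded minimal surface has area $W$.
\item[(ii)] Every sweepout contains a member of area at least $W$.
\item[(iii)] Every connected orientable embedded minimal surface $\Sigma$ separates $M$. It lies in a sweepout $\{\Sigma^s\}_{|s|\le1}$ with $\Sigma^0=\Sigma$ and $|\Sigma^s|<|\Sigma|$ for $s\neq0$. For small $|s|$, $\Sigma^s$ is the normal graph of $s\phi_1$, where $\phi_1>0$ is the first eigenfunction of $J$.
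\item[(iv)] Embedded minimal surfaces with bounded area and index are compact under smooth convergence with multiplicity one.
\end{enumerate}
\end{Proposition}

Part (i) is \cite[Theorem 1.1]{Z} together with \cite[Theorem 1.5]{KMN}. Part (ii) follows from the discretization in \cite[Section 5]{Z}. Part (iii) is \cite[Propositions 3.5 and 3.6]{Z}; the form of $\Sigma^s$ for small $|s|$ is given in the proof there. Part (iv) is proved in \cite{Sh}.

\begin{Proposition}[\cite{LS,G}]\label{B2}
Let $\Psi$ be a smooth function with compact superlevel sets on a finite dimensional manifold. Let $\gamma_0:D^j\to\{\Psi>a\}$ be continuous, and put $c=\sup_\gamma\min\Psi\circ\gamma$. Here $\gamma$ ranges over the maps homotopic to $\gamma_0$ in $\{\Psi>a\}$, relative to $\partial D^j$. If $\Psi\circ\gamma_0>c$ on $\partial D^j$, then $\Psi$ has a critical point at level $c$ whose Hessian has at most $j$ positive eigenvalues.
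\end{Proposition}

\end{document}
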